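\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Subconvexity for $\rm GL(3)$ beyond the exponent $3/5$]{Poincar\'e series and subconvexity beyond the exponent $3/5$ for $\rm GL(3)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

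\begin{abstract}
For every Hecke--Maass cusp form $\pi$ for $\rm SL_3(\BZ)$, self-dual or not, we prove that
$$L(1/2+it,\pi)\ll_{\pi,\varepsilon}(1+|t|)^{531/892+\varepsilon},\qquad \tfrac{531}{892}=0.5952\ldots$$
This improves the exponent $5/8$ of Aggarwal, Leung and Munshi.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of result}

An $L$-function of degree $d$ is $O((1+|t|)^{d/4+\varepsilon})$ at $s=1/2+it$ by convexity, and the Lindel\"of hypothesis predicts that $d/4$ may be replaced by $0$. The usual benchmark in between is the Weyl exponent $d/6$. For the Riemann zeta function it was reached by Hardy and Littlewood, and it has since been lowered to $13/84$ by Bourgain \cite{Bou}. In degree two it was reached by Good \cite{Good}, and it was recently passed by Holowinsky, Munshi, Sharma and Streipel \cite{HMSS}.

In degree three the Weyl exponent $1/2$ is not known for any cusp form. For self-dual forms Li \cite{Li} obtained the exponent $11/16$. It was reduced to $2/3$ by McKee, Sun and Ye \cite{MSY}, to $5/8$ by Nunes \cite{Nun}, to $3/5$ by Lin, Nunes and Qi \cite{LNQ}, and to $4/7$ by Dasgupta, Leung and Young \cite{DLY}. All these results use the non-negativity of certain central values, which is not available in general.

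For general forms the first subconvex exponent, again $11/16$, is due to Munshi \cite{Mun}, and Aggarwal \cite{Agg} improved it to $27/40$. Aggarwal, Leung and Munshi \cite{ALM} then estimated the second moment over an interval of length $t^{2/3}$ and deduced that
\begin{equation*}
L(\tfrac12+it,\pi)\ll_{\pi,\varepsilon}(1+|t|)^{5/8+\varepsilon}.
\end{equation*}
As far as we know, this is the strongest published bound in this generality. Smaller savings are known in every degree by work of Nelson \cite{Nel}, and in degree three over number fields by work of Schumacher \cite{Sch}.

\subsection{Statement of Results and Methodology}

Let $\pi$ be a Hecke--Maass cusp form for $\rm SL_3(\BZ)$, and write $L(s,\pi)=\sum_{n\ge1}\lambda(n)n^{-s}$ for $\mathrm{Re}(s)>1$.

\begin{Theorem}\label{main}
For all real $t$ and all $\varepsilon>0$,
\begin{equation*}
L(\tfrac12+it,\pi)\ll_{\pi,\varepsilon}(1+|t|)^{\frac{531}{892}+\varepsilon},\qquad \frac{531}{892}=\frac35-\frac{21}{4460}.
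\end{equation*}
\end{Theorem}

This falls short of the Weyl exponent, and for self-dual forms the exponent $4/7$ remains better.

The proof uses no average over $t$, no delta method and no Voronoi summation. We write a partial sum of the $L$-function as the inner product of a vector of $\pi$ with a Poincar\'e series, and we estimate the norm of that series. In effect this is a second moment over forms of level one whose archimedean components lie in a thin set. The computation of the norm follows Bump, Friedberg and Goldfeld \cite{BFG}. The vector is modelled on the microlocalized vectors of Nelson and Venkatesh \cite{NV,Nel} and on the analytic newvectors of Jana and Nelson \cite{JN}, but we construct it directly from the Casimir equations. We treat the Kloosterman sums of the long Weyl element by the parametrization of K\i ral and Nakasuji \cite{KN}; see also \cite{BB,You}.

After Poisson summation and reciprocity we are left with sums
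\begin{equation}\label{model}
\sum_{q_1}\sum_{q_2}\Big(\frac{q_2}{q_1}\Big)^{it}e\Big(\frac{q_2\overline{q_1}}{a_1}+\frac{q_1\overline{q_2}}{a_2}\Big)e\Big(\Phi\Big(\log\frac{q_2}{q_1}\Big)\Big).
\end{equation}
Kernels of this shape are handled by repeated use of the Cauchy--Schwarz inequality in \cite{ALM}, and by the large sieve in \cite{DLY}. In our setting the large sieve leads to the exponent $3/5$.

To go further we use the oscillation of $(q_2/q_1)^{it}$, which the large sieve ignores. We apply the Cauchy--Schwarz inequality twice. Each time we partly uncouple the size of the outer variable from its residue class, which enlarges the diagonal but removes most of the dual frequencies. Lengthening a sum in order to shorten its dual is an idea of Heath-Brown \cite{HB}. The remaining sum is within reach of van der Corput's method, which is also the last step in \cite{HMSS}.

\subsection*{Notations}
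We write $e(x)=e^{2\pi ix}$. Replacing $\pi$ by its dual if necessary, we assume that $t$ is large and positive, and we put $T=t/2\pi$. The symbol $\varepsilon$ stands for a small positive number, not always the same, and implied constants may depend on $\pi$ and $\varepsilon$. We write $a\lesssim b$ for $a\ll t^\varepsilon b$. A quantity is \emph{negligible} if it is smaller than every fixed power of $t$. A smooth function is \emph{flat} if it is $O(1)$, and so is each of its partial derivatives. The letters $w,w_1$ denote flat weights whose support has bounded diameter; they may change from line to line. The following parameters are fixed throughout:
\begin{equation}\label{par}
\Lambda=t^{1/446},\quad Y=\Lambda^{177},\quad A=\frac{t}{Y^2}=\Lambda^{92},\quad \sigma=\frac{A^2}{Y}=\Lambda^{7},\quad r=Y^{-1/2}=\frac{\sigma^{1/2}}{A},\quad \omega_0=\sigma r .
\end{equation}
Theorem \ref{main} asserts that $|L(1/2+it,\pi)|^2\lesssim Y^3$.

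\section{Sketch of Proof}

This section is heuristic and is not used later. We consider $S(N)\approx N^{-1/2}\sum_{n\asymp N}\lambda(n)n^{-it}$ with $N=t^{3/2}$, put $X=N/t$, and keep only the generic terms.

\subsection{Poincar\'e series and Poisson summation}
Our Poincar\'e series gives $|S(N)|^2\ll Y^3(1+|\CK|)$, where $\CK$ is a sum of Kloosterman sums with moduli $q_1,q_2\asymp N/Y^2=AX$. Poisson summation in the two copies of $n$ yields
$$\CK\approx\frac{1}{Y^{3/2}A^2X}\sum_{a_1,a_2\asymp A}\CB,$$
where $\CB$ is the sum \eqref{model} with $\Phi$ of size $Y$.

\subsection{The large sieve}
The large sieve gives $\CB\ll A^2XY^{1/2}$, so that $\CK\ll\sigma$. The choice $\sigma=1$ would mean $Y=t^{2/5}$ and the exponent $3/5$. For a smaller $Y$ we have to save a further factor $\sigma$ in $\CB$.

\subsection{Cauchy--Schwarz twice}
The first application keeps $\sigma^2$ dual frequencies, and the second keeps $\sigma^4$. The two surviving copies of $q_1$ are congruent modulo $a_1$, say $q$ and $q+a_1d$, and $d\ll X\sigma^6/A$. We then have to save $\sigma^7(Y/A)^{1/2}$ in
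$$\sum_d\Big|\sum_q\gamma(q)\Big(1+\frac{a_1d}{q}\Big)^{it}\Big|,$$
where $\gamma$ is bounded and has period $a_1$.

\subsection{Final calculations}
Poisson summation in $q$ saves $A/\sigma^3$. Differencing in the dual variable, followed by the second derivative test in $d$, saves a further $(X\sigma^{12}/A^2)^{1/6}$. The total is enough when $\sigma^{92}\le A^7$, and this explains \eqref{par}.

\section{Preliminaries on automorphic forms}

\subsection{Approximate functional equation}
By \cite[Theorem 5.3 and Proposition 5.4]{IK} and a dyadic partition,
\begin{equation}\label{afe}
L(\tfrac12+it,\pi)\lesssim1+\sup_{N\le t^{3/2+\varepsilon}}|S(N)|,\qquad S(N)=\sum_n\lambda(n)F(n),\quad F(n)=\frac{n^{-it}}{\sqrt N}V\Big(\frac nN\Big),
\end{equation}
with $V$ flat and supported in $[1,2]$. The Rankin--Selberg bound $\sum_{n\le x}|\lambda(n)|^2\ll x^{1+\varepsilon}$ gives $|S(N)|^2\lesssim N$. We may therefore assume that $N\ge Y^3$, that is,
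\begin{equation}\label{Xrange}
\Lambda^{85}\le X:=N/t\lesssim\Lambda^{223}.
\end{equation}

\subsection{The Whittaker model}
Let $G={\rm SL}_3(\BR)$ and $\Gamma={\rm SL}_3(\BZ)$. We identify $G$ with ${\rm PGL}_3(\BR)$ by dividing a matrix by the real cube root of its determinant. Let $U$ be the upper unipotent subgroup, and let $P$ be the subgroup with bottom row $(0,0,*)$. Then $U\backslash P$ is the quotient of ${\rm GL}_2(\BR)$ by its upper unipotent subgroup, and we give it the invariant measure. Put
$$\psi(u)=e(Y(u_{12}+u_{23})),\qquad \bt_n=\mathrm{diag}(n/Y,1,Y),\qquad \psi_n(u)=\psi(\bt_nu\bt_n^{-1})=e(nu_{12}+u_{23}).$$
Conjugation by $\bt_n$ multiplies the measure on $U$ by $n^2/Y^4$. We also write $\pi$ for the subrepresentation of $L^2(\Gamma\backslash G)$ generated by the form.

\begin{Lemma}\label{whit}
There is a map $\phi\mapsto W_\phi$ from the smooth vectors of $\pi$ to smooth functions on $G$, commuting with right translations, such that $W_\phi(ug)=\psi(u)W_\phi(g)$ and the following hold.
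\begin{enumerate}
\item For $n\ge1$, $\int_{U(\BZ)\backslash U}\phi(ug)\overline{\psi_n(u)}\,du=n^{-1}\lambda(n)W_\phi(\bt_ng)$.
\item $\langle\phi,\phi'\rangle=c_\pi Y^{-1}\int_{U\backslash P}W_\phi\overline{W_{\phi'}}$, where $c_\pi>0$ depends only on $\pi$.
\item Every smooth function on $P$ that transforms by $\psi$ under $U$ and has compact support modulo $U$ is the restriction of some $W_\phi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $Y=1$, part (1) is the usual relation between Fourier coefficients and Hecke eigenvalues, part (2) is the Rankin--Selberg formula for the inner product \cite[\S4]{JS}, and part (3) is \cite[Proposition 5]{Jac}. For general $Y$ we replace $W_\phi(g)$ by $W_\phi(\bt_1^{-1}g)$. This multiplies the integral in (2) by $Y$.
\end{proof}

\section{Preliminary lemmas}

We use the following standard facts. Part (1) is Weil's bound \cite{Weil}, parts (2) and (3) are due to van der Corput \cite[Chapter 2]{GK}, and part (4) is from \cite{MV}.

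\begin{Lemma}\label{tools}
\begin{enumerate}
\item For squarefree $q$ we have $S(a,b;q)\ll q^{1/2+\varepsilon}(a,q)^{1/2}$ and
$$\sum_{\substack{x\bmod q\\(x(x+b),q)=1}}e\Big(\frac{a(\overline{x+b}-\overline x)+a'x}{q}\Big)\ll q^{1/2+\varepsilon}(ab,q)^{1/2}.$$
\item If $g$ is real and $|g''|\asymp\eta$ on an interval $I$, then $\sum_{n\in I}e(g(n))\ll(1+|I|)\eta^{1/2}+\eta^{-1/2}$.
\item If $(b_\ell)$ is supported on $M$ consecutive integers and $1\le\ell_0\le M$ is an integer, then
$$\Big|\sum_\ell b_\ell\Big|^2\le\frac{2M}{\ell_0}\sum_{|\ell-\ell'|<\ell_0}\Big(1-\frac{|\ell-\ell'|}{\ell_0}\Big)b_\ell\overline{b_{\ell'}}.$$
\item If the real numbers $u_n$ are $\eta$-spaced, then $\int_{-\CT}^{\CT}|\sum_nb_ne(\tau u_n)|^2d\tau\ll(\CT+\eta^{-1})\sum_n|b_n|^2$.
\end{enumerate}
\end{Lemma}

The next lemma uncouples the size of a variable from its residue class. It combines Gallagher's inequality \cite{Gal} with Poisson summation.

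\begin{Lemma}\label{uncouple}
Let $\CG(n,y)$ have period $q$ in $n\in\BZ$, and be smooth and compactly supported in $y\in\BR$. Let $H\ge1$ and $\eta>0$ with $H\eta\le q$. Then
$$\sum_{n}|\CG(n,n)|^2\ll\frac1{\eta H}\sum_{i=0,1}\ \sum_{|h|\le H}\Big|\sum_{n\bmod q}e\Big(\frac{hn}q\Big)\int_\BR|(\eta\partial_y)^i\CG(n,y)|^2e\Big(-\frac{hy}q\Big)dy\Big|.$$
\end{Lemma}

\begin{proof}
Fix a non-negative Schwartz function $\varpi$, at least $1$ on $[-1,1]$, whose Fourier transform is supported in $[-1,1]$. Since $\eta\le q/H$,
$$|\CG(n,n)|^2\ll\frac1\eta\sum_{i=0,1}\int_{n}^{n+\eta}|(\eta\partial_y)^i\CG(n,y)|^2dy\le\frac1\eta\sum_{i=0,1}\int_\BR\varpi\Big(\frac{H(n-y)}q\Big)|(\eta\partial_y)^i\CG(n,y)|^2dy.$$
Now sum over $n$ by Poisson summation modulo $q$.
\end{proof}

\section{Stationary phase analysis}

Parts (1) and (2) of the next lemma are contained in \cite[\S8]{BKY} and \cite{KPY}. Part (3) is van der Corput's lemma.

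\begin{Lemma}\label{stat}
\begin{enumerate}
\item Let $W$ be supported in an interval of bounded length, with $W^{(j)}\ll Z_0^j$ for $j\ge0$, where $Z_0\ge1$. Let $g$ be real, with $|g'|\gg Z\ge Z_0$ and $g^{(j)}\ll Z$ for $j\ge2$. Then $\int We(g)\ll_k(Z_0/Z)^k$ for every $k$.
\item Let $\Xi(\eta,\mathbf y)$ be real and flat, with $|\Xi_{\eta\eta}|\gg1$, on a fixed neighbourhood of a box containing the support of $w(\eta,\mathbf y)$. If $Z\ge t^\varepsilon$, then up to a negligible error
$$\int w(\eta,\mathbf y)e(Z\,\Xi(\eta,\mathbf y))\,d\eta=Z^{-1/2}w_1(\mathbf y)e(Z\chi(\mathbf y)).$$
Here $\chi(\mathbf y)$ is the critical value of $\Xi(\cdot,\mathbf y)$, and $w_1(\mathbf y)=0$ unless the critical point lies in the support of $w$.
\item If $k\ge2$ and $|g^{(k)}|\ge Z$ on an interval $I$, then $\int_IWe(g)\ll_k(\sup|W|+\int|W'|)Z^{-1/k}$.
\end{enumerate}
\end{Lemma}

\section{Main Calculations}

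\subsection{A test vector}
Let $B\subset G$ be the group of matrices
\begin{equation}\label{coord}
b=\begin{pmatrix}b_1&0&0\\ s+v&b_2&0\\ b_0&s-v&b_3\end{pmatrix},\qquad b_1,b_2,b_3>0,\quad b_1b_2b_3=1 .
\end{equation}
The set $UB$ is open in $G$, and on it $dg=du\,db$ with $db$ a right Haar measure. We call a function on $B$ \emph{adapted} if it is flat, with support in a bounded set, in the scaled coordinates
$$s,\quad b_0,\quad v/r,\quad (b_1-1)/r,\quad (b_2-1)/r .$$
Matrix multiplication shows that the product and the inverse in $B$ are flat maps in these coordinates, on bounded sets.

\begin{Lemma}\label{vector}
There are a smooth vector $\phi\in\pi$ and a function $\CW$ on $G$ with the following properties. The function $\CW$ vanishes outside $UB$, satisfies $\CW(ub)=\psi(u)\CW(b)$, and is adapted on $B$. Moreover
$$\|\phi\|^2\asymp r^3/Y,\qquad\Big|\int_BW_\phi(b)\overline{\CW(b)}\,db\Big|\gg r^3.$$
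\end{Lemma}

\begin{proof}
The three-dimensional group $C=B\cap P$ is open in $U\backslash P$; let $dp$ be the induced measure. Let $W_0(p)$ be a fixed real bump function of $r^{-1}\log p$, not identically zero. By Lemma \ref{whit} there is a $\phi$ such that $W=W_\phi$ equals $W_0$ on $C$ and vanishes on $P\smallsetminus UC$, and $\|\phi\|^2\asymp r^3/Y$. Put $\be=E_{21}+E_{32}$, so that $\be^2=E_{31}$ as matrices. We claim that
\begin{equation}\label{invariant}
\|d\pi(\be)\phi\|+\|d\pi(E_{31})\phi\|\ll\|\phi\|.
\end{equation}

Write $\partial_{ij}W(g)=\frac d{dx}W(\exp(xE_{ij})g)|_{x=0}$. Then $\partial_{12}W=\partial_{23}W=2\pi iYW$ and $\partial_{13}W=0$. The operators $\sum\partial_{ij}\partial_{ji}$ and $\sum\partial_{ij}\partial_{jk}\partial_{ki}$ are bi-invariant, so they act on $W$ by scalars depending only on $\pi$. Reorder them so that $\partial_{12},\partial_{23},\partial_{13}$ act first and the $\partial_{ii}$ act last. Every monomial has weight zero under the diagonal torus. Hence
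\begin{align*}
4\pi iY(\partial_{21}+\partial_{32})W&=Q_2W,\\
3(2\pi iY)^2\partial_{31}W&=Y(Q_1\partial_{21}+Q_1'\partial_{32})W+Q_3W,
\end{align*}
where $Q_j,Q_j'$ are polynomials of degree at most $j$ in the $\partial_{ii}$, with bounded coefficients. The fields $\partial_{21}$ and $\partial_{ii}$ are tangent to $P$ and to $C$, and each costs a factor $1/r$ on $W_0$. So the two equations show that all first derivatives of $W$ vanish on $P$ outside the support of $W|_P$. As $r^{-2}=Y$, they also show that on $C$
$$(\partial_{21}+\partial_{32})W\ll1,\qquad \partial_{31}W\ll1,\qquad \partial_{21}W,\ \partial_{32}W\ll1/r .$$
At a point $p$ in the support of $W_0$, the right derivative along the matrix $\be^j$ is the left derivative along $p\be^jp^{-1}=\be^j+O(r)$, which is strictly lower triangular. It is therefore $O(1)$, and \eqref{invariant} follows from Lemma \ref{whit}(2).

Put $z(\mathbf s)=\exp(s_1\be+s_2E_{31})$. By \eqref{invariant}, $\|\pi(z(\mathbf s))\phi-\phi\|\le\frac12\|\phi\|$ on a disc about $\mathbf s=0$ that depends only on $\pi$. Let $W_1\ge0$ be a fixed bump function of integral $1$ on this disc. The map $(p,\mathbf s)\mapsto pz(\mathbf s)$ is a diffeomorphism from $C\times\BR^2$ to $B$. By right invariance, $db=\jmath(p)\,dp\,d\mathbf s$ for a fixed smooth function $\jmath>0$. We define
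$$\CW(upz(\mathbf s))=\psi(u)\jmath(p)^{-1}W_0(p)W_1(\mathbf s).$$
If $b=pz(\mathbf s)$, then $p$ and $b$ have the same diagonal, and $p_{21}=2v+(1-b_2/b_3)(s-v)$. Thus $\CW$ is adapted. Finally
$$\int_BW_\phi\overline{\CW}\,db=\frac Y{c_\pi}\int W_1(\mathbf s)\langle\pi(z(\mathbf s))\phi,\phi\rangle\,d\mathbf s,$$
and the real part of this is at least $Y\|\phi\|^2/2c_\pi\gg r^3$.
\end{proof}

\subsection{The Poincar\'e series}
Define
$$\CP(g)=\sum_n\frac{\overline{F(n)}}n\sum_{\gamma\in U(\BZ)\backslash\Gamma}\CW(\bt_n\gamma g),\qquad \varphi(g)=r^{-3}\int_B\CW(gb)\overline{\CW(b)}\,db .$$
The function $\CP$ has compact support in $\Gamma\backslash G$. Like $\CW$, the function $\varphi$ vanishes outside $UB$, transforms by $\psi$, and is adapted on $B$. Unfolding and Lemma \ref{whit}(1) give
$$\langle\phi,\CP\rangle=Y^{-4}S(N)\int_BW_\phi\overline\CW\,db .$$
By Lemma \ref{vector} and the Cauchy--Schwarz inequality, $|S(N)|^2\ll Y^7r^{-3}\|\CP\|^2$. We unfold $\|\CP\|^2$ as well and write $g=u\bt_m^{-1}b$. This gives
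\begin{equation}\label{unfold}
|S(N)|^2\ll Y^3\sum_{m,n}F(m)\overline{F(n)}\,\frac mn\sum_{\gamma\in U(\BZ)\backslash\Gamma}\int_{U(\BZ)\backslash U}\varphi(\bt_n\gamma u\bt_m^{-1})\overline{\psi_m(u)}\,du .
\end{equation}

For $g\in G$ put
$$D_1(g)=g_{31},\qquad D_2(g)=g_{21}g_{32}-g_{22}g_{31}=D_1(g^{-1}).$$
These functions are invariant under $U$ on both sides.

We first dispose of the $\gamma$ with $D_1(\gamma)D_2(\gamma)=0$. Suppose that $\bt_n\gamma u\bt_m^{-1}\in Ub$, with $b\in B$ in the support of $\varphi$. If $D_1(\gamma)=0$, then $|b_{32}|\asymp Y|\gamma_{32}|$, which forces $\gamma_{32}=0$. If $D_2(\gamma)=0$, then likewise $|(b^{-1})_{32}|\asymp Y|(\gamma^{-1})_{32}|$, which forces $(\gamma^{-1})_{32}=0$. In both cases $\gamma\in P$. The integral over $u_{13}$ then vanishes unless $\gamma_{21}=0$. Since $b$ has positive diagonal, only $\gamma\in U(\BZ)$ remains. This term contributes $\varphi(1)\sum|F(n)|^2\ll1$ to the sum in \eqref{unfold}.

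If $D=(D_1,D_2)$ has non-zero entries, let $\bw(D)$ be the antidiagonal element of $G$ with these invariants. Every $g$ with $D(g)=D$ is uniquely of the form $u'\bw(D)u''$ with $u',u''\in U$, and
\begin{equation}\label{bruhat}
u'_{12}=\frac{g_{11}g_{32}-g_{12}g_{31}}{D_2},\quad u'_{23}=\frac{g_{21}}{D_1},\quad u''_{12}=\frac{g_{32}}{D_1},\quad u''_{23}=\frac{g_{21}g_{33}-g_{23}g_{31}}{D_2}.
\end{equation}
Define
\begin{equation}\label{nudef}
\nu(D)=|D_1D_2|\int_U\varphi(\bw(D)u)\overline{\psi(u)}\,du .
\end{equation}
We group the remaining $\gamma$ in \eqref{unfold} into double cosets and unfold the integral to $U$. We obtain
\begin{equation}\label{key}
|S(N)|^2\ll Y^3(1+|\CK|),
\end{equation}
where
\begin{equation*}
\CK=\sum_{m,n}F(m)\overline{F(n)}\sum_{d_1,d_2\ne0}\frac{\mathrm{Kl}(m,n;d_1,d_2)}{|d_1d_2|}\,\nu\Big(\frac{d_1Y^2}{(m^2n)^{1/3}},\frac{d_2Y^2}{(mn^2)^{1/3}}\Big).
\end{equation*}
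Here $\mathrm{Kl}(m,n;d_1,d_2)$ is the sum of $\psi_n(u')\psi_m(u'')$ over the classes $\gamma=u'\bw(d_1,d_2)u''$ in $U(\BZ)\backslash\Gamma/U(\BZ)$. Our aim is to show that $\CK\lesssim1$.

The next lemma is proved in Appendix \ref{appnu}.

\begin{Lemma}\label{nu}
The function $\nu$ is smooth and vanishes unless $D_1,D_2\ll1$. Let $t^{-2}\ll\delta_1,\delta_2\ll1$, and consider $D$ with $|D_i|\asymp\delta_i$. Put
$$\delta=\max(\delta_1,\delta_2),\quad\delta'=\min(\delta_1,\delta_2),\quad E=D_1+D_2,\quad y_1=D_2/D_1^2,\quad y_2=D_1/D_2^2 .$$
\begin{enumerate}
\item We have $(y_1\partial_{y_1})^{k_1}(y_2\partial_{y_2})^{k_2}\nu\ll t^{O(1)}\CT_1^{k_1}\CT_2^{k_2}$, where $\CT_i=Y(\sqrt{|E|+r\delta}+r)/\delta_i$ and the exponent $O(1)$ is absolute.
\item Suppose that $\delta\gg1/A$ and $|E|\asymp\omega\delta$ with $\omega\gg\omega_0$. If $E<0$, then $\nu=0$. On the part where $E>0$, up to a negligible error, $\nu$ is an integral of functions
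$$w\cdot e\Big(\pm(1+\sigma^{-1/2}\tilde w)\frac{2YE^{3/2}}{D_1D_2}\Big)$$
against a measure of mass $\lesssim r^3(\omega\delta)^{-1/2}(\delta'/\delta)^{1/2}$. Here $w$ and $\tilde w$ are flat functions of $\log|D_1|$, $\log|D_2|$ and $\log E$, and $\tilde w$ is real.
\item Let $1/A\ll\rho\ll1$ and $K(u)=w(u/\omega_0)\,\nu(\mp\rho e^{-u/3},\pm\rho e^{u/3})$, with $w$ supported in a fixed bounded set. Then $\widehat K(\tau)\ll r^3(Y\rho)^{-1/3}$, and the integral of $|\widehat K(\tau)|$ over $|\tau|\ge t^\varepsilon Y(\omega_0/\rho)^{1/2}$ is negligible.
\end{enumerate}
\end{Lemma}

\subsection{The Kloosterman sum}
The following is a form of the decomposition in \cite{KN}. We include a proof to fix the conventions.

\begin{Lemma}\label{kloos}
With $\beta_1=(q_2+\overline\alpha q_1)/f$ and $\beta_2=(q_1+\alpha q_2)/f$, we have
$$\mathrm{Kl}(m,n;d_1,d_2)=\sum_{\substack{f\ge1\\ d_i=fq_i}}f\sumstar_{\substack{\alpha\bmod f\\ f\mid q_1+\alpha q_2}}\ \sumstar_{a_1\bmod q_1}\ \sumstar_{a_2\bmod q_2}e\Big(\frac{ma_1+\beta_1\overline{a_1}}{q_1}+\frac{na_2+\beta_2\overline{a_2}}{q_2}\Big).$$
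\end{Lemma}

\begin{proof}
Write the bottom rows of $\gamma$ and $\gamma^{-1}$ as $(fq_1,fa_1,*)$ and $(f'q_2,-f'a_2,*)$, with $f,f'\ge1$ and $(a_i,q_i)=1$. The entries $u_{12}$ of the two copies of $U(\BZ)$ reduce $a_1$ modulo $q_1$ and $a_2$ modulo $q_2$. For each choice of representatives fix
$$p=\begin{pmatrix}a_2&*\\q_2&e_2\end{pmatrix},\qquad p'=\begin{pmatrix}e_1&*\\q_1&a_1\end{pmatrix}$$
in ${\rm SL}_2(\BZ)$, embedded in the upper left corner of $\Gamma$. Then $p^{-1}\gamma p'^{-1}$ has bottom row $(0,f,*)$, and its inverse has bottom row $(0,-f',*)$. Hence $f=f'$ and
$$\gamma=p\begin{pmatrix}1&k&*\\0&\alpha&*\\0&f&\overline\alpha\end{pmatrix}p'.$$
The subgroup $u_{12}=0$ of $U(\BZ)$ is normalized by $p$ and $p'$. Its double cosets of middle factors are indexed by $k\bmod f$ and $\alpha\in(\BZ/f\BZ)^\times$. The entry $k$ can be absorbed into $p'$ by changing $e_1$ to $e_1+kq_1$. Multiplying out and using \eqref{bruhat}, we get
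$$\psi_n(u')\psi_m(u'')=e\Big(\frac{ma_1+\beta_1(e_1+kq_1)}{q_1}+\frac{na_2+\beta_2e_2}{q_2}\Big).$$
The sum over $k$ gives the factor $f$ and the condition $\beta_1\in\BZ$, which is equivalent to $\beta_2\in\BZ$.
\end{proof}

\subsection{Poisson summation}
We insert Lemma \ref{kloos} and apply Poisson summation in $m$ and $n$. This gives
\begin{multline}\label{poisson}
\CK=\sum_f\frac1f\sumstar_{\alpha\bmod f}\ \sum_{\substack{q_1,q_2\ne0\\ f\mid q_1+\alpha q_2}}\ \sum_{\substack{a_1,a_2\in\BZ\\(a_i,q_i)=1}}\frac{1}{|q_1q_2|}e\Big(\frac{\beta_1\overline{a_1}}{q_1}+\frac{\beta_2\overline{a_2}}{q_2}\Big)\\
\times\iint F(m)\overline{F(n)}e\Big(\frac{ma_1}{q_1}+\frac{na_2}{q_2}\Big)\nu(D)\,dm\,dn .
\end{multline}
Here $|D_i|\asymp\delta_i=f|q_i|Y^2/N$, and $y_1=mq_2/(fY^2q_1^2)$, $y_2=nq_1/(fY^2q_2^2)$. By Lemma \ref{nu}(1), the operators $m\partial_m$ and $n\partial_n$ cost at most $\CT_1$ and $\CT_2$ on $\nu$, where we now take
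$$\CT_i=Y(\sqrt\delta+r)/\delta_i\ll N/(Y|q_i|).$$

Suppose that $a_1\ne0$. The frequency $N|a_1/q_1|$ is then much larger than $\CT_1$. By Lemma \ref{stat}(1), up to a negligible error we may assume that $a_1/q_1\asymp1/X$ and restrict smoothly to
$$m=z_1T|q_1/a_1|,\qquad z_1-1\lesssim t^{-1/2}+\CT_1/t .$$
The same holds for $n=z_2T|q_2/a_2|$ when $a_2\ne0$, with $-a_2/q_2\asymp1/X$. So if $a_i\neq0$, then $\delta_i\asymp f|a_i|/A\gg1/A$ and $\CT_i\ll\delta_i^{-1}(t\delta/A)^{1/2}$. Hence
\begin{equation}\label{zrange}
z_i-1\lesssim t^{-1/2}(\delta/\delta_i)^{1/2}.
\end{equation}

Next suppose that $a_1=0$. Then $q_1=\pm1$, so $\alpha$ is determined by $q_2$, and the term is negligible unless $\CT_1\ge t^{1-\varepsilon}$. If also $a_2=0$, then $\CT_1\ll N^{1/2}+NY^{-3/2}\lesssim\Lambda^{404}$, which is too small. If $a_2\ne0$, then $\delta_1\lesssim Y/t$ and $\delta_2\gg1/A$, so Lemma \ref{nu}(2) applies with $\omega=1$. Its phase is $\pm2Y\sqrt{y_1}\,(1+o(1))$, and the second derivative of this phase in $\log m$ has size $\CT_1\ge t^{1-\varepsilon}$. By Lemma \ref{stat}(3) in $\log m$ and by \eqref{zrange} for $z_2$, the double integral is $\lesssim Xr^3\delta_1^{1/2}/\delta_2$. There are $O(A\delta_2)$ values of $a_2$ for each $q_2$. These terms therefore contribute
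$$\lesssim AXr^3(Y/t)^{1/2}\lesssim\Lambda^{-85}.$$
The case $a_2=0$ is symmetric.

\subsection{Reduction to a bilinear sum}\label{reduce}
We now fix $f$, $\alpha$, $z_1$, $z_2$ and non-zero $a_1,a_2$. This fixes the signs of $q_1$ and $q_2$. By reciprocity,
$$e\Big(\frac{\beta_1\overline{a_1}}{q_1}\Big)=e\Big(-\frac{\beta_1\overline{q_1}}{a_1}\Big)e\Big(\frac{\overline\alpha}{fa_1}\Big)e\Big(\frac{q_2}{fa_1q_1}\Big),\qquad\frac{q_2}{fa_1q_1}=\frac{2\pi y_1}{z_1A},$$
and similarly for the index $2$. From now on we write $a_i,q_i$ for their absolute values, and we take $\delta_i=fa_i/A\ll1$. The product $D_1D_2$ does not depend on $q_1,q_2$. In fact
$$|D_1|=\rho e^{-u/3},\qquad|D_2|=\rho e^{u/3},\qquad u=\log(q_2/q_1)+\text{constant},$$
where $\rho\asymp(\delta_1\delta_2)^{1/2}$ is fixed and $u$ lies in an interval of bounded length. Let $K(u)$ be the product of $\nu(D)$ and the two factors $e(\pm2\pi y_i/z_iA)$.

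Write $a_i=g_ic_i$, where $c_i$ is the product of the primes that divide $a_i$ exactly once and do not divide $fa_{3-i}$. Put
$$c=c_1c_2,\qquad g=g_1g_2,\qquad X_0=X/f .$$
Then $c$ is squarefree and coprime to $fg$, and $g$ is a squarefull number times a divisor of $f$. Consequently
\begin{equation}\label{gsum}
\sum_{f,a_1,a_2\ll A}\frac{g^{1/2}}{fa_1a_2}\lesssim1 .
\end{equation}

We split $q_i$ into residue classes modulo $fg_i$. At most $fg$ pairs of classes satisfy the congruence in \eqref{poisson}. On such a pair write $q_i=fg_i(j_i+\xi_i)$ with $j_i\in\BZ$, choosing the representative $fg_i\xi_i$ to be a multiple of $c$. We factor $e(\pm\beta_1\overline{q_1}/a_1)$ by the Chinese remainder theorem. The part modulo $c_1$ is a constant times $e(\epsilon_1j_2\overline{j_1}/c_1)$, with $(\epsilon_1,c_1)=1$. The part modulo $g_1$ is a linear phase in $j_1,j_2$, because $q_1$ is fixed modulo $g_1$. The same applies to the index $2$.

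We are thus led to sums
\begin{equation}\label{Bdef}
\CB(K)=\sum_{\substack{j_1,j_2\\(j_i,c_i)=1}}V_1\Big(\frac{x_1}{X_0}\Big)V_2\Big(\frac{x_2}{X_0}\Big)\Big(\frac{x_2}{x_1}\Big)^{it}e\Big(\theta_1j_1+\theta_2j_2+\frac{\epsilon_1j_2\overline{j_1}}{c_1}+\frac{\epsilon_2j_1\overline{j_2}}{c_2}\Big)K(u).
\end{equation}
Here $x_i=(j_i+\xi_i)/c_i$, $u=\log(x_2/x_1)+u_0$, the numbers $\theta_i,u_0$ are real, and the $V_i$ are flat and supported in a fixed compact subset of $(0,\infty)$.

The substitution of $z_1,z_2$ in \eqref{poisson} gives the weight $T^2/(Na_1a_2)$. By \eqref{zrange}, the pair $(z_1,z_2)$ ranges over an area $\lesssim t^{-1}(\delta/\delta')^{1/2}$. Since $fg/(Xa_1a_2)=1/(cX_0)$, we have proved that
\begin{equation}\label{reduction}
\CK\lesssim1+\sum_f\sum_{a_1,a_2\ll A/f}\Big(\frac\delta{\delta'}\Big)^{1/2}\frac{\sup|\CB(K)|}{cX_0}.
\end{equation}
In view of \eqref{gsum}, it remains to prove the following estimate.

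\begin{Theorem}\label{bilinear}
For the sums just described,
\begin{equation}\label{target}
\Big(\frac\delta{\delta'}\Big)^{1/2}\frac{|\CB(K)|}{cX_0}\lesssim\frac{g^{1/2}}{fa_1a_2}=\frac{fg^{1/2}}{\sigma Y\delta\delta'} .
\end{equation}
\end{Theorem}

We split $K$ smoothly into $O(\log t)$ pieces. If $D_1D_2>0$, every piece is called \emph{regular}, and we put $\omega=1$. If $D_1D_2<0$, there may be one \emph{singular} piece, supported on $u\ll\omega_0$. The others are regular, with $\min(1,|u|)\asymp\omega\gg\omega_0$. A regular piece is supported in an interval whose length is a small multiple of $\omega$, and $|E|\asymp\omega\delta$ there. For a regular piece put
\begin{equation}\label{Zkappa}
Z=\frac{Y(\omega\delta)^{3/2}}{\delta\delta'},\qquad\kappa=\frac{(\delta\delta')^{1/2}(\omega\delta)^{1/4}}{fg^{1/2}}\ll1 .
\end{equation}

The phases $2\pi y_i/z_iA$ are $O(\delta/\delta')$. On the singular piece they can be absorbed into the weight. On a regular piece they are $O(Y^{-1/4}Z)$, and they can be absorbed into the function $\tilde w$ of Lemma \ref{nu}(2). By that lemma, \eqref{target} for a regular piece follows from
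\begin{equation}\label{target2}
\frac{|\CB(K_0)|}{cX_0Z^{1/2}}\lesssim\frac1{\sigma\kappa},\qquad K_0(u)=w(u/\omega)e(\Phi(u)).
\end{equation}
Here $\Phi$ has size $Z$. It is a constant multiple of $\cosh(u/3)^{3/2}$ or $|\sinh(u/3)|^{3/2}$, times a factor $1+\sigma^{-1/2}\tilde w(u/\omega)$ with $\tilde w$ flat. Appendix \ref{appphase} shows that
\begin{equation}\label{Phi}
\Phi^{(k)}\ll Z\omega^{-k},\qquad|\Phi''|\asymp Z\omega^{-2},\qquad|\Phi''-\Phi'''|\asymp Z\omega^{-3},
\end{equation}
where the last estimate requires $u>0$ in the case of $\sinh$. Interchanging the indices $1$ and $2$ and taking complex conjugates preserves the shape of \eqref{Bdef} and changes the sign of $u$. So we may assume \eqref{Phi} in all cases.

\section{The large sieve bound}\label{sieve}

\begin{Lemma}\label{crude}
Suppose that $\widehat K\ll\Omega$, and that the integral of $|\widehat K(\tau)|$ over $|\tau|\ge t^\varepsilon\CT$ is negligible. Then, up to a negligible error,
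$$\frac{|\CB(K)|}{cX_0}\lesssim\Omega\Big(1+\frac fX\Big)\prod_{i=1,2}\Big(\CT+\frac{g_iX}{A\delta_i}\Big)^{1/2}.$$
\end{Lemma}

\begin{proof}
Apply Fourier inversion to $K$, and fix $j_i\equiv n_i\bmod c_i$. The variables separate, and
$$\CB(K)=\int\widehat K(\tau)e(\tau u_0)\sumstar_{n_1\bmod c_1}\ \sumstar_{n_2\bmod c_2}S_1S_2\,d\tau,\qquad S_1=\sum_{j_1\equiv n_1\,(c_1)}\mathfrak a_{j_1}e\Big(\frac{\epsilon_2j_1\overline{n_2}}{c_2}-\tau\log x_1\Big).$$
Here $\mathfrak a_{j_1}\ll1$ is supported on $x_1\asymp X_0$, and $S_2$ is similar. By orthogonality modulo $c_2$,
$$\sumstar_{n_1}\sumstar_{n_2}|S_1|^2\le c_2\sum_{n\bmod c}\Big|\sum_{j_1\equiv n\,(c)}\mathfrak a_{j_1}e(-\tau\log x_1)\Big|^2 .$$
By Lemma \ref{tools}(4), the integral of this over $\tau\lesssim\CT$ is $\lesssim c(X_0+1)(\CT+X_0/c_2)$. Now use the Cauchy--Schwarz inequality and $X_0/c_i=g_iX/(A\delta_i)$.
\end{proof}

\subsection{The singular piece}
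Here $\delta\asymp\delta'\asymp\rho$. By Lemmas \ref{nu}(3) and \ref{crude}, the left side of \eqref{target} is
$$\lesssim\frac{fg^{1/2}}{\delta^{4/3}}\,r^3Y^{-1/3}\Big(Y\omega_0^{1/2}+\frac XA\Big)\lesssim\frac{fg^{1/2}}{\delta^2}\Lambda^{-188}.$$
Since $\sigma Y=\Lambda^{184}$, this proves \eqref{target} for the singular piece.

\subsection{Regular pieces with small $\kappa$}
By \eqref{Phi} and Lemma \ref{stat}, we may apply Lemma \ref{crude} to $K_0$ with $\Omega=\omega Z^{-1/2}$ and $\CT=Z/\omega$. This gives
$$\frac{|\CB(K_0)|}{cX_0Z^{1/2}}\lesssim\Big(1+\frac fX\Big)\big(1+g^{1/2}(\eta^{1/2}+\eta)\big),\qquad\eta=\frac{\omega X}{A\delta'Z}=\frac{X}{AY(\omega\delta)^{1/2}} .$$
We have $X/(AY)\lesssim\Lambda^{-46}$ and $fg^{1/2}\kappa\le\delta(\omega\delta)^{1/4}$. Therefore
$$\kappa\,\frac{|\CB(K_0)|}{cX_0Z^{1/2}}\lesssim\kappa+\frac1X+\Lambda^{-23}+\Lambda^{-46}\omega_0^{-1/4}\ll\kappa+\frac1\sigma .$$
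This proves \eqref{target2} when $\kappa\le1/\sigma$.

\section{Cauchy--Schwarz inequality and Poisson summation}\label{cauchy}

In this section we prove \eqref{target2} when $\kappa>1/\sigma=\Lambda^{-7}$.

\subsection{Preparation}
Put
$$H=(\sigma\kappa)^2=\Lambda^{14}\kappa^2,\qquad X_1=\omega X_0,\qquad\mu=X_1/Z .$$
Since $c_i=A\delta_i/(fg_i)$, the definitions \eqref{Zkappa} give
\begin{equation}\label{sizes}
A\kappa^2\ll c_i\ll A,\qquad c\gg A^2\kappa^2,\qquad\omega/f\gg\kappa^4,\qquad Y\omega^{3/2}\ll Z\ll Y\omega^2\kappa^{-2}.
\end{equation}
Together with \eqref{Xrange}, these imply $X_1\ge1$, $Z\gg Y\kappa^6$, and
\begin{equation}\label{sizes2}
\mu\ll\frac{X_0}{Y\omega^{1/2}}\lesssim\Lambda^{46}\kappa^{-2},\qquad\frac{H^2\mu}{c_i}\lesssim\Lambda^{-18},\qquad\frac{c_2^{1/2}}{H^2}\gg\Lambda^{18}\kappa^{-3}.
\end{equation}

We cut the range of $(x_1,x_2)$ smoothly into $O(1/\omega)$ squares whose side is a small multiple of $X_1$. On each square,
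$$V_1V_2K_0=w(\xi,\eta)e(Z\Psi(\xi,\eta)),\qquad\xi=x_1/X_1,\quad\eta=x_2/X_1 .$$
We have $\partial_{x_1}\partial_{x_2}\Phi=-\Phi''/(x_1x_2)$ and $\partial_{x_1}\partial_{x_2}^2\Phi=(\Phi''-\Phi''')/(x_1x_2^2)$. So by \eqref{Phi} the function $\Psi$ is flat on a neighbourhood of the square, and there
\begin{equation}\label{Psi}
|\Psi_{\xi\eta}|\asymp|\Psi_{\xi\eta\eta}|\asymp1 .
\end{equation}
Let $\CB$ denote the sum over one square. It is enough to show that
\begin{equation}\label{target3}
|\CB|^2\lesssim c^2X_1^2Z/H .
\end{equation}
Below, $x$ and $x'$ are the values of $x_1$ at $j_1=j$ and $j_1=j'$, and $\mathfrak a(j)=x^{-it}e(\theta_1j)$.

\subsection{First application}
We apply the Cauchy--Schwarz inequality to the sum over $j_2$, which has $O(c_2X_1)$ terms. The inner sum is $\CG(j_2,j_2)$, where
$$\CG(n,y)=\mathbf 1_{(n,c_2)=1}\sum_{(j,c_1)=1}\mathfrak a(j)\,e\Big(\frac{\epsilon_1n\overline j}{c_1}+\frac{\epsilon_2j\overline n}{c_2}\Big)w(\xi,\eta)e(Z\Psi(\xi,\eta)),\qquad\eta=\frac{y+\xi_2}{c_2X_1}.$$
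We use Lemma \ref{uncouple} with modulus $c$, scale $c_2\mu$ and parameter $H$, as \eqref{sizes2} allows. The operator $c_2\mu\,\partial_y$ only changes the weight $w$, so we do not distinguish its two terms. Opening the square and summing over $n$ modulo $c$ gives
\begin{equation}\label{first}
|\CB|^2\ll\frac{cX_1Z}{H}\sum_{|h|\le H}|\CE_h|,\qquad\CE_h=\sum_{(j,j')\in\mathcal C_h}\mathfrak a(j)\overline{\mathfrak a(j')}\,S_h(j-j')\,I_h(x,x').
\end{equation}
Here $\mathcal C_h$ is the set of pairs with $(jj',c_1)=1$ and $\epsilon_1c_2(\overline j-\overline{j'})+h\equiv0\bmod c_1$. Further, $S_h(n)=S(h\overline{c_1},\epsilon_2n;c_2)$ and
$$I_h(x,x')=\int w(\xi,\eta)\overline{w(\xi',\eta)}\,e\Big(Z\Psi(\xi,\eta)-Z\Psi(\xi',\eta)-\frac{hX_1\eta}{c_1}\Big)d\eta .$$
On $\mathcal C_h$, each of $j$ and $j'$ determines the other modulo $c_1$. We shall prove that
\begin{equation}\label{Eh}
\CE_0\lesssim cX_1,\qquad\CE_h\lesssim(h,c_2)^{1/2}cX_1/H\quad(0<|h|\le H).
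\end{equation}
These bounds imply \eqref{target3}.

If $h=0$, then $j'=j+c_1d$ with $d\in\BZ$. By \eqref{Psi} the integral is negligible unless $d\lesssim\mu$, and $|S_0(c_1d)|\le(d,c_2)$. Hence $\CE_0\lesssim c_1X_1(c_2+\mu)\ll cX_1$.

For $h\ne0$ put
$$Z_1=|h|X_1/c_1,\qquad R_1=\mu Z_1,\qquad\Delta=R_1/X_1=|h|\mu/c_1\lesssim\Lambda^{-18}.$$
If $Z_1\le t^\varepsilon$, then $I_h$ is negligible unless $x-x'\lesssim\mu$, and $\mu\lesssim c_1/Z\le1$. Weil's bound then gives $\CE_h\lesssim c_1X_1c_2^{1/2}(h,c_2)^{1/2}$, which is sufficient by \eqref{sizes2}.

Suppose that $Z_1>t^\varepsilon$, and write $x'=x+R_1\zeta$. The phase of $I_h$ is $Z_1\Xi$, where
$$\Xi(\xi,\zeta,\eta)=\Delta^{-1}\big(\Psi(\xi,\eta)-\Psi(\xi+\Delta\zeta,\eta)\big)\mp\eta .$$
By \eqref{Psi}, the integral is negligible unless $|\zeta|\asymp1$. In that range $\Xi$ is flat, $|\Xi_{\eta\eta}|\asymp|\Xi_{\zeta\eta}|\asymp1$, and $\Xi_{\zeta\zeta}\ll\Delta$. By Lemma \ref{stat}(2) we may replace $I_h$ by
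\begin{equation}\label{Ih}
Z_1^{-1/2}w_1(\xi,\zeta)e(Z_1\chi(\xi,\zeta)),\qquad|\chi_{\zeta\zeta}|=|\Xi_{\zeta\zeta}-\Xi_{\zeta\eta}^2/\Xi_{\eta\eta}|\asymp1,
\end{equation}
with $\chi$ flat. After a partition of unity with $O(1)$ terms, these properties of $\chi$ hold on a convex neighbourhood of the support of $w_1$.

\subsection{Second application}
We insert \eqref{Ih} into $\CE_h$ and apply the Cauchy--Schwarz inequality to the sum over $j'$, which has $O(c_1X_1)$ terms. The inner sum is $\CG(j',j')$, where now
$$\CG(n,y)=\sum_{j:\,(j,n)\in\mathcal C_h}\mathfrak a(j)S_h(j-n)\,w_1(\xi,\zeta)e(Z_1\chi(\xi,\zeta)),\qquad\zeta=\frac{y-j}{c_1R_1}.$$
We use Lemma \ref{uncouple} with modulus $c$, scale $c_1\mu$ and parameter $H^2$, which \eqref{sizes2} again allows. The operator $c_1\mu\,\partial_y$ only changes $w_1$. We call the dual variable $k$.

When the square is opened, the two copies of $j$ are congruent modulo $c_1$; we call them $j$ and $j+c_1d$. The class of $n$ modulo $c_1$ is determined by that of $j$. Opening the Kloosterman sums, we find that the sum modulo $c_2$ is
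$$\sum_{n\bmod c_2}S_h(j-n)\overline{S_h(j+c_1d-n)}\,e\Big(\frac{k\overline{c_1}n}{c_2}\Big)=c_2\,e\Big(\frac{k\overline{c_1}j}{c_2}\Big)\mathfrak K_k(d),$$
where, with $k'=k\overline{\epsilon_2c_1}$,
$$\mathfrak K_k(d)=\sum_{\substack{b\bmod c_2\\(b(b+k'),c_2)=1}}e\Big(\frac{h\overline{c_1}(\overline{b+k'}-\overline b)-\epsilon_2c_1db}{c_2}\Big).$$
We have $|\mathfrak K_0(d)|\le(d,c_2)$, and $\mathfrak K_k(d)\lesssim c_2^{1/2}(hk,c_2)^{1/2}$ by Lemma \ref{tools}(1).

In the integral we substitute $y=j+c_1R_1\zeta$. This produces the factor $e(-kj/c)$, and
$$e(k\overline{c_1}j/c_2)\,e(-kj/c)=e(-k\overline{c_2}j/c_1).$$
All the arithmetic dependence on $j$ is therefore contained in a function $\gamma(j)$ of period $c_1$ with $|\gamma|\le1$, which does not depend on $d$. We arrive at
\begin{equation}\label{second}
|\CE_h|^2\ll\frac{cX_1}{H^2}\sum_{|k|\le H^2}\CF_k,\qquad\CF_k=\sum_d|\mathfrak K_k(d)|\,\Big|\sum_j\gamma(j)\Big(1+\frac dx\Big)^{it}J_k(x,d)\Big|,
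\end{equation}
where
\begin{align*}
J_k(x,d)&=\int w_1(\xi,\zeta)\,\overline{w_1\Big(\xi+\frac d{X_1},\zeta-\frac d{R_1}\Big)}\,e(\Upsilon)\,d\zeta,\\
\Upsilon&=Z_1\chi(\xi,\zeta)-Z_1\chi\Big(\xi+\frac d{X_1},\zeta-\frac d{R_1}\Big)-\frac{kR_1\zeta}{c_2}.
\end{align*}
Since $\Delta$ is small and $|\chi_{\zeta\zeta}|\asymp1$, we have
\begin{equation}\label{Ups}
|\partial_d\partial_\zeta\Upsilon|\asymp1/\mu,\qquad\partial_\zeta\Upsilon\big|_{d=0}=-kR_1/c_2,\qquad\partial_\zeta^i\Upsilon\ll|d|/\mu\quad(i\ge2).
\end{equation}
To obtain \eqref{Eh}, it is enough to show that
\begin{equation}\label{Fk}
\CF_0\lesssim cX_1,\qquad\CF_k\lesssim(hk,c_2)^{1/2}cX_1/H^2\quad(0<|k|\le H^2).
\end{equation}

For $k=0$, the integral is negligible unless $d\lesssim\mu$, by \eqref{Ups}. So $\CF_0\lesssim c_1X_1(c_2+\mu)\ll cX_1$.

\subsection{The non-zero frequencies}
For $k\neq0$ put
$$Z_2=\frac{|k|R_1}{c_2}=\frac{|hk|\mu X_1}{c},\qquad R_2=\mu Z_2,\qquad R_3=\mu Z_2^{1/2}.$$
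If $Z_2\le t^\varepsilon$, then again only $d\lesssim\mu$ matter. In this case $\mu^2\lesssim c/Z\ll\Lambda^7\kappa^{-6}$, so $1+\mu\ll c_2^{1/2}/H^2$ by \eqref{sizes2}. The trivial estimate for the sum over $j$ then gives \eqref{Fk}.

Let $Z_2>t^\varepsilon$. By \eqref{Ups} we may assume that $|d|\asymp R_2$. Since $R_2\le R_1$, the phase $\Upsilon$ is then $Z_2$ times a flat function of $(\xi,d/R_2,\zeta)$. We cut the ranges of $\xi$ and $\zeta$ smoothly into intervals of length $Z_2^{-1/2}$. On each pair of intervals the integral over $\zeta$ is negligible unless $\partial_\zeta\Upsilon\lesssim Z_2^{1/2}$. By \eqref{Ups}, this confines $d$ to an interval of length $\lesssim R_3$. If $R_3\le c_2^{1/2}/H^2$, the trivial estimate gives \eqref{Fk} once more.

Suppose finally that $R_3>c_2^{1/2}/H^2$, and put $\varrho=\omega Z_2^{-1/2}$. The intervals for $x$ have length $\varrho X_0$. We cut the range of $d$ smoothly into intervals of length $\varrho R_2=\omega R_3$, which is at least $1$ by \eqref{sizes} and \eqref{sizes2}. For fixed $\zeta$, on each resulting box, Taylor's formula expresses $\Upsilon$ as an affine function of $(x,d)$ plus a flat function of $(x/\varrho X_0,\,d/\varrho R_2)$. So the following lemma applies to each box.

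\begin{Lemma}\label{box}
Let $0<\varrho\le1$ and $1/\varrho\le R\le t^{-\varepsilon}X_0$. Put
$$M=\varrho TR/X_0^2,\qquad\ell_0=\lceil(R^2/X_0)^{1/3}\rceil,$$
and assume that $\min(M,\varrho^2X_0)\ge t^\varepsilon\ell_0$. Let $\gamma$ have period $c_1$ with $|\gamma|\le1$, and let $\theta\in\BR$. Suppose that the weight below is supported where $x\asymp X_0$ and $|d|\asymp R$. Then, with $x=(j+\xi_1)/c_1$,
$$\sum_d\Big|\sum_j\gamma(j)\,w\Big(\frac x{\varrho X_0},\frac d{\varrho R}\Big)\Big(1+\frac dx\Big)^{it}e(\theta x)\Big|\ll\varrho R\cdot c_1\varrho X_0\cdot\Big(\frac{M+c_1}{c_1\varrho X_0\ell_0}\Big)^{1/2}.$$
\end{Lemma}

\begin{proof}
Call the inner sum $\Sigma(d)$. Poisson summation gives
$$\Sigma(d)=c_1\sum_{\ell\in\BZ}\gamma_\ell\int w\Big(\frac x{\varrho X_0},\frac d{\varrho R}\Big)e\Big(T\log\Big(1+\frac dx\Big)+(\theta+\ell)x\Big)dx .$$
By Parseval's identity, the sum of $|\gamma_\ell|^2$ over any $c_1$ consecutive integers is at most $1$. The second derivative of the phase in $x$ has size $M/(\varrho X_0)$, and the first derivative varies by $O(M)$ over the box. So only $\ell$ in an interval of length $O(M)$ matter. By Lemma \ref{stat}(2), up to a negligible error,
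$$\Sigma(d)=c_1\Big(\frac{\varrho X_0}{M}\Big)^{1/2}\sum_\ell\gamma_\ell\,w_1\Big(\frac\ell M,\frac d{\varrho R}\Big)e(\Phi^*(\ell,d)),$$
where $\Phi^*$ is the critical value of the phase.

The derivative $\partial_\ell\Phi^*$ equals the critical point, which is
$$(bd+d^2/4)^{1/2}-d/2,\qquad b=\frac{T}{\theta+\ell},\quad |b|\asymp \frac{X_0^2}{R}.$$
Hence
$$-\partial_d^2\partial_\ell\Phi^*=\tfrac14b^2(bd+d^2/4)^{-3/2}\asymp X_0/R^2 .$$
We apply Lemma \ref{tools}(3) to the sum over $\ell$. We then sum over $d$ by Lemma \ref{tools}(2) and partial summation. This gives
$$\sum_d|\Sigma(d)|^2\ll\frac{c_1^2\varrho X_0}{\ell_0}\Big(1+\frac M{c_1}\Big)\Big(\varrho R+\sum_{1\le n<\ell_0}\Big(\varrho\sqrt{nX_0}+\frac R{\sqrt{nX_0}}\Big)\Big).$$
The last bracket is $O(\varrho R)$, because $(\ell_0-1)^3\le R^2/X_0$ and $\ell_0\le\varrho^2X_0$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

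We check the hypotheses with $R=R_2$. Put $\vartheta=|hk|/H^3\le1$. From \eqref{sizes} and \eqref{sizes2},
\begin{equation}\label{R2M}
R_2\ll\frac{|hk|X_0^3}{cY^2}\ll\vartheta\kappa^4\Lambda^{-496}X_0^3,\qquad M^2=\frac{|hk|\omega^6T^2}{cZ^3}\gg|hk|\kappa^6\Lambda^{177}=\vartheta\kappa^{12}\Lambda^{219}.
\end{equation}
As $X_0\lesssim\Lambda^{223}$ and $\kappa>\Lambda^{-7}$, it follows that
$$R_2/X_0\lesssim\Lambda^{-50},\qquad\ell_0\lesssim\Lambda^{41},\qquad M\gg\Lambda^{67},\qquad\frac1{\varrho^2X_0}=\frac{|hk|\mu}{\omega c}\lesssim\Lambda^{-96}\kappa^{-2}\le\Lambda^{-82}.$$
So Lemma \ref{box} applies. We add up the boxes and integrate over $\zeta$, and obtain
$$\CF_k\lesssim c_2^{1/2}(hk,c_2)^{1/2}\cdot R_3\cdot c_1X_1\cdot\Big(\frac{M+c_1}{c_1\varrho X_0\ell_0}\Big)^{1/2}=(hk,c_2)^{1/2}\frac{cX_1}{H^2}\,\mathcal Q^{1/2}.$$
Here, since $R_3^2=\mu R_2$,
$$\mathcal Q=\frac{H^4\mu R_2(M+c_1)}{c\varrho X_0\ell_0}\le\Big(1+\frac{c_1}M\Big)\cdot\frac{H^4\mu T}{c}\cdot\Big(\frac{R_2}{X_0^2}\Big)^{4/3}.$$
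By \eqref{sizes}, \eqref{sizes2} and \eqref{R2M}, the three factors satisfy
$$1+\frac{c_1}M\ll\kappa^{-6}\vartheta^{-1/2},\qquad\frac{H^4\mu T}c\lesssim\kappa^4\Lambda^{364},\qquad\Big(\frac{R_2}{X_0^2}\Big)^{4/3}\lesssim\vartheta^{4/3}\kappa^{16/3}\Lambda^{-364}.$$
Hence $\mathcal Q\lesssim1$. This proves \eqref{Fk}, and with it \eqref{Eh}, \eqref{target3} and \eqref{target2}.

\section{Final Bound}

Sections \ref{sieve} and \ref{cauchy} cover every piece of $K$, so Theorem \ref{bilinear} holds. By \eqref{reduction} and \eqref{gsum} we have $\CK\lesssim1$. Then \eqref{key} gives $|S(N)|^2\lesssim Y^3$ in the range \eqref{Xrange}, and the same bound is trivial for smaller $N$. From \eqref{afe} we conclude that
$$L(\tfrac12+it,\pi)\lesssim Y^{3/2}=t^{531/892},$$
which is Theorem \ref{main}.

\appendix

\section{Integral Analysis}

\subsection{Proof of Lemma \ref{nu}}\label{appnu}

For $b$ as in \eqref{coord} we have $D_1=b_0$ and $D_2=s^2-v^2-b_2D_1$. This gives the support of $\nu$, and it shows that
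\begin{equation}\label{s2}
s^2=E+(b_2-1)D_1+v^2 .
\end{equation}
Write $b=u'\bw(D)u''$. By \eqref{bruhat},
$$u'_{12}=\frac{b_1(s-v)}{D_2},\qquad u'_{23}=\frac{s+v}{D_1},\qquad u''_{12}=\frac{s-v}{D_1},\qquad u''_{23}=\frac{b_3(s+v)}{D_2},$$
and $u''_{13}=b_3/D_1$. So the integrand of \eqref{nudef} has compact support of volume $t^{O(1)}$, and $\nu$ is smooth. Let $\Theta$ be the sum of the four displayed entries. Then
\begin{equation}\label{Theta}
D_1D_2\,\Theta=2sE+D_1\big((b_1+b_3-2)s+(b_3-b_1)v\big).
\end{equation}

The measure on $U\backslash G$ is a constant multiple of $|D_1D_2|\,dD_1\,dD_2\,du''$. Also $\varphi(\bw(D)u'')\overline{\psi(u'')}=\varphi(b)e(-Y\Theta)$. Therefore $\nu$ is a constant multiple of the density of the image of $\varphi(b)e(-Y\Theta)\,db$ under $b\mapsto D$. Explicitly,
\begin{equation}\label{fibre}
\nu(D)=\sum_{\pm}\iiint\varphi_1(b)\,e(-Y\Theta)\,\frac{dv\,db_1\,db_2}{2|s|},
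\end{equation}
where $\varphi_1$ is adapted and $s$ runs over the real solutions of \eqref{s2}. Finally, the integral in \eqref{nudef} equals $r^{-3}\int_G\CW(\bw(D)g)\overline{\CW(g)}\,dg$, and $\bw(D_1,D_2)^{-1}=\bw(D_2,D_1)$. Hence
\begin{equation}\label{herm}
\nu(D_2,D_1)=\overline{\nu(D_1,D_2)} .
\end{equation}

\smallskip\noindent\emph{Part (1).}
Left multiplication of $\bw(D)$ by $a=\mathrm{diag}(a_1,a_2,a_3)\in B$ multiplies $y_1$ by $a_2/a_3$ and $y_2$ by $a_1/a_2$. Moreover
$$\varphi(a\bw(D)u'')=e\Big(-Y\frac{a_1}{a_2}u'_{12}-Y\frac{a_2}{a_3}u'_{23}\Big)\varphi(ab).$$
On the support of $\varphi$, \eqref{s2} gives $Yu'_{23}\ll\CT_1$ and $Yu'_{12}\ll\CT_2$. Each derivative of $\varphi(ab)$ in $a$ costs $1/r\ll\CT_i$. The claim follows on differentiating \eqref{nudef} under the integral sign.

\smallskip\noindent\emph{Part (2).}
Since $\delta\gg1/A$, we have $r\ll\sigma^{1/2}\delta$, and hence $r\delta+r^2\ll\sigma^{-1/2}|E|$. If $E<0$, then \eqref{s2} has no solution. If $E>0$, then for fixed $v,b_1,b_2$ the formulas \eqref{s2} and \eqref{Theta} show that the integrand of \eqref{fibre} is $(\omega\delta)^{-1/2}$ times a function of the stated form. The variables $v,b_1,b_2$ range over a volume $O(r^3)$. This proves the claim when $\delta'\asymp\delta$.

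By \eqref{herm}, it remains to treat the case where $\delta_1/\delta_2$ is smaller than a suitable constant. Then $|s|\asymp\delta^{1/2}$, and for fixed $D,b_1,b_2$,
$$\partial_v\Theta=\frac vs\Big(\frac2{D_1}+\frac{b_1+b_3}{D_2}\Big)+\frac{b_3-b_1}{D_2},\qquad\partial_v^k\Theta\ll\frac{|s|^{1-k}}{\delta'}\quad(k\ge2).$$
If $|v|\ge t^\varepsilon r(\delta'/\delta)^{1/2}$, the first term dominates, and $Y|v\,\partial_v\Theta|\asymp Yv^2/(\delta^{1/2}\delta')\gg t^{2\varepsilon}$. By Lemma \ref{stat}(1), applied on dyadic ranges, these $v$ contribute negligibly. Removing them smoothly gains the factor $(\delta'/\delta)^{1/2}$.

\smallskip\noindent\emph{Part (3).}
Here $E\ll\omega_0\rho$ and $r^2\ll\omega_0\rho$, so $s\ll(\omega_0\rho)^{1/2}$. By part (1), each derivative of $K$ costs at most $\CT=Y(\omega_0/\rho)^{1/2}$. This gives the decay of $\widehat K$.

Let $\tau\lesssim\CT$. We insert \eqref{fibre} into $\widehat K(\tau)$, fix $v,b_1,b_2$, and change the variable from $u$ to $s$. Since $s^2-v^2=\pm\rho(e^{u/3}-b_2e^{-u/3})$, both $u$ and $D_1/\rho$ are flat functions of $s^2/\rho$. The measure $du/2|s|$ becomes $ds/\rho$ times such a function. By \eqref{s2} and \eqref{Theta},
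$$-\rho^2\Theta=2s^3-2v^2s+D_1\big((b_1+b_3-2b_2)s+(b_3-b_1)v\big).$$
The third derivative of the right side in $s$ is $12+O(r)$. The third derivative of $\tau u$ is $\ll|\tau s|/\rho^2\lesssim Y\omega_0/\rho^2$. So the third derivative of the full phase has size $Y/\rho^2$. The weight has bounded variation, and Lemma \ref{stat}(3) gives
$$\widehat K(\tau)\ll r^3\rho^{-1}(\rho^2/Y)^{1/3}=r^3(Y\rho)^{-1/3}.$$
This completes the proof of Lemma \ref{nu}.\qed

\subsection{Proof of \eqref{Phi}}\label{appphase}

Put $\mathsf c=\cosh(u/3)$ and $\mathsf s=\sinh(u/3)$. For $\Phi_0=\mathsf c^{3/2}$ we have
$$\Phi_0''=\frac{3\mathsf c^2-1}{12\,\mathsf c^{1/2}},\qquad\Phi_0''-\Phi_0'''=\frac{18\mathsf c^3-6\mathsf c-(9\mathsf c^2+1)\mathsf s}{72\,\mathsf c^{3/2}}\ge\frac{\mathsf c^{3/2}}{36},$$
since $\mathsf s\le\mathsf c$ and $\mathsf c\ge1$. For $\Phi_0=\mathsf s^{3/2}$ with $u>0$ we have
$$\Phi_0''=\frac{3\mathsf s^2+1}{12\,\mathsf s^{1/2}},\qquad\Phi_0''-\Phi_0'''=\frac{18\mathsf s^3+6\mathsf s-(9\mathsf s^2-1)\mathsf c}{72\,\mathsf s^{3/2}}\ge\frac{1+9\mathsf s^3}{72\,\mathsf s^{3/2}},$$
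since $\mathsf s\mathsf c\le\mathsf s^2+1/2$. In both cases
$$\Phi_0^{(k)}\ll\Phi_0\omega^{-k},\qquad\Phi_0''\asymp\Phi_0\omega^{-2},\qquad\Phi_0''-\Phi_0'''\asymp\Phi_0\omega^{-3}.$$
The factor $1+\sigma^{-1/2}\tilde w(u/\omega)$ changes the $k$-th derivative of $\Phi$ by $O(\sigma^{-1/2}Z\omega^{-k})$. This proves \eqref{Phi} for large $t$.\qed

\end{document}
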